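\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fg}{\mathfrak{g}}

\title{Simple Lyapunov Spectrum for Typical Conservative Diffeomorphisms}
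\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compose a volume-preserving or symplectic diffeomorphism of a closed manifold with a small random diffeomorphism, which is sampled once and then iterated. We prove two results on the Lyapunov exponents of the resulting deterministic map. First, for perturbations of class $C^{1+\beta}$ with any $\beta<1$, we determine their averages up to an additive constant independent of the original map. Second, for small $\beta$ and every smooth original map, we show that almost surely the exponents are simple at almost every point. Consequently, every smooth area-preserving or symplectic diffeomorphism is a $C^{1+\beta}$ limit of maps which are nonuniformly hyperbolic on a set of full volume. The proof adapts Drogin's lower bound on Lyapunov gaps: we deform the perturbation so that an orbit stays fixed while its derivative moves along a hyperbolic flow. The main technical input is an estimate on close returns.
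\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a $C^1$ diffeomorphism of a closed $d$-dimensional manifold which preserves a volume $m$. By the theorem of Oseledets, the Lyapunov exponents
\[
\lambda_k(f,x)=\lim_{T\to\infty}\frac1T\log s_k\bigl(Df^T(x)\bigr)
\]
exist for almost every $x$. Here $s_1\geq\dots\geq s_d$ are the singular values. For maps of class $C^{1+\beta}$, Pesin \cite{Pesin77} showed that a positive exponent gives positive entropy, and that the dynamics is essentially Bernoulli wherever no exponent vanishes.

The basic problem is to decide how often this happens. There are obstructions at both ends of the regularity scale. A $C^1$-generic area-preserving map is either Anosov or has zero exponents almost everywhere \cite{Bochi}. In high regularity, KAM theory gives open sets of maps whose exponents vanish on a set of positive volume \cite{Poschel}. Between the two lie the H\"older classes. Pesin conjectured \cite{Pesin07} that every volume-preserving $C^{1+\alpha}$ diffeomorphism can be approximated, in that class, by ones with nonzero exponents on a set of positive volume. We show that in the low H\"older classes a suitable random perturbation of any smooth map separates all the exponents, almost surely and on a set of full volume.

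\subsection{Main Results}
Let $M$ be a closed connected manifold of dimension $d\geq2$. We equip it with either a volume form or a symplectic form, and normalize the volume $m$ to be a probability measure. A diffeomorphism is \textit{conservative} if it preserves the given form. By an \textit{$\epsilon$-perturbation of class $C^r$} we mean a random conservative diffeomorphism whose law is carried by a compact subset of the $\epsilon$-ball about the identity in $C^r$. We write $\Lambda_k=\lambda_1+\dots+\lambda_k$.

Our first theorem says that after such a perturbation the averaged exponents can be read off from a single iterate.

\begin{theorem}\label{thm:sums}
Fix $\beta\in(0,1)$ and $\epsilon>0$. There are an $\epsilon$-perturbation $h$ of class $C^{1+\beta}$ and a constant $C$ such that, for every conservative $C^1$ diffeomorphism $f_0$ and every $k\leq d$,
\[
\left|\E\int\Lambda_k(h\circ f_0,x)\,dm(x)-\int\log\|\wedge^kDf_0\|\,dm\right|\leq C.
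\]
\end{theorem}

This is informative when $f_0$ stretches strongly. Our second and main theorem requires no stretching.

\begin{theorem}\label{thm:gaps}
There is $c_d>0$, depending only on $d$, with the following property. For every $\alpha\in[0,1]$ and $\epsilon>0$ there is an $\epsilon$-perturbation $h$ of class $C^{1+c_d\alpha}$ such that, for every conservative $C^{1+\alpha}$ diffeomorphism $f_0$, almost surely
\[
\lambda_1(h\circ f_0,x)>\lambda_2(h\circ f_0,x)>\dots>\lambda_d(h\circ f_0,x)
\]
for $m$-almost every $x$.
\end{theorem}

\begin{remark}
The law of $h$ does not depend on $f_0$. Since $f_1\circ h\circ f_0$ is conjugate to $h\circ f_0\circ f_1$, the case $\alpha=0$ says that simple spectrum is \textit{prevalent} in the group of conservative $C^1$ diffeomorphisms: the exceptional maps form a Haar null set (see \cite{Christensen,HSY}). Thus, for non-Anosov surface maps, measure and Baire category give opposite answers.
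\end{remark}

\begin{corollary}\label{cor:density}
Let $\alpha\in(0,1]$ and $\beta=c_d\alpha$. Every conservative $C^{1+\alpha}$ diffeomorphism is a $C^{1+\beta}$ limit of conservative $C^{1+\beta}$ diffeomorphisms with the following properties.
\begin{enumerate}
\item Every invariant set of positive volume carries positive metric entropy.
\item If $d=2$, or in the symplectic case, all exponents are nonzero almost everywhere. Up to a null set, $M$ is then a countable union of ergodic components of positive volume, each Bernoulli up to a finite cycle.
\end{enumerate}
\end{corollary}

\subsection{Examples and Discussion}
Consider the standard map
\[
f_K(x,y)=(2x-y+K\sin2\pi x,\ x)
\]
on the torus. For $K\geq1$ we have $\int\log\|Df_K\|\,dm=\log K+O(1)$. By Theorem \ref{thm:sums} and Pesin's formula, the expected metric entropy of $h\circ f_K$ is $\log K+O(1)$. Theorem \ref{thm:gaps} applies to every $K$, including the integrable case $K=0$. It says that almost surely its perturbation leaves no invariant set of positive area with zero exponents. By KAM theory, this would be false for small perturbations of class $C^r$ with $r$ large.

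Corollary \ref{cor:density} gives the conclusion of Pesin's conjecture for surfaces, and of its symplectic analogue in every dimension, with full volume in place of positive volume. It falls short of the conjecture as posed in two respects. The approximation is in $C^{1+c_d\alpha}$ rather than $C^{1+\alpha}$, and our $c_d$ is small. Also, for volume-preserving maps with $d\geq3$, simplicity allows one exponent to vanish, and we do not exclude this. We do not prove ergodicity. Our perturbations have infinitely many parameters, so we say nothing about $f_K$ itself.

\subsection{Proof Sketch}
The perturbation is an infinite composition of \textit{layers}. A layer of scale $\ell$ and amplitude $\sigma$ consists of independent random bumps, supported on cubes of side $\ell$, with derivatives $1+O(\sigma)$. As long as an orbit enters no cube twice, the layer acts on it like noise which is independent in time.

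The first step uses the key idea of Drogin \cite{Drogin}. He bounds a Lyapunov gap from below by the smoothness of the law of a random matrix along a hyperbolic flow which fixes a flag. He obtains this smoothness by lifting the flow to the underlying random parameters. We lift the same flow to the parameters of one bump, in a way which does not move the orbit. This gives
\[
\log\frac{s_k}{s_{k+1}}\bigl(Df^T\bigr)\geq c\sigma^2T
\]
with high probability along orbits which enter no cube twice.

Every orbit eventually returns, so this estimate only concerns finite times. To pass to infinite time we double $T$ repeatedly. At each doubling, one bump of a much finer layer prevents cancellation between the two halves of the product. The total loss is $O(T^{2/3})$, provided returns within time $T$ are not closer than $\exp(-CT^{2/3})$. We prove this by a bisection argument. If the midpoint of an almost closed orbit is isolated, then a bump there, together with volume preservation, shows that closing is unlikely. If it is not isolated, there is an almost closed orbit of half the length.

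It remains to find layers with $\sigma^2T\gg T^{2/3}$. In the $C^1$ class, bisection suffices. In a H\"older class $\sigma$ is a power of $\ell$, so we must exclude returns for a time polynomial in $1/\ell$. Here there is a dichotomy. Either the orbit stretches, and small random translations spread it out, or the dynamics is almost linear, and its first close return has no shorter one inside it.

\subsection{Related Work}
The relevant literature falls into three parts.

\textit{Abundance of nonzero exponents.}
Katok \cite{Katok} and Dolgopyat--Pesin \cite{DP} constructed nonuniformly hyperbolic maps on every closed manifold of dimension at least two. The $C^1$-generic picture is described in \cite{Bochi,BV,ACW}. The closest density results we know are those of Liang--Yang \cite{LY} and Berger--Turaev \cite{BT}. The former obtain nonzero exponents on a set of positive volume after a $C^1$-small perturbation. The latter prove Herman's positive entropy conjecture, by creating a chaotic island from an elliptic point of a surface map with a $C^\infty$-small perturbation. Both are constructions, and both give a set of positive rather than full volume. We know of no earlier almost sure result, or full-volume result in a H\"older class, which applies to an arbitrary smooth map.

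\textit{Random perturbations.}
Blumenthal--Xue--Young \cite{BXY} obtained exponents of order $\log K$ for the standard map with small noise which is resampled at every step. Ledrappier--Shub--Sim\'o--Wilkinson \cite{LSSW} studied whether exponents of such random compositions control the mean exponent of the deterministic maps in a family. Theorem \ref{thm:sums} is an estimate of this kind. Kaloshin--Hunt \cite{KH} controlled periodic points of prevalent diffeomorphisms by reducing to almost periodic orbits without shorter returns. Our bisection is in the same spirit.

\textit{Gaps and multiscale arguments.}
The argument of \cite{Drogin} rests on the entropy formulas of Furstenberg, Ledrappier and Lessa \cite{Furstenberg,Ledrappier,Lessa}. We replace entropy by an $L^2$ estimate, a device which also goes back to \cite{Furstenberg}, in order to get an exponential tail. Gaps of order $\sigma^2$ for non-stationary products with independent noise were proved by Bednarski--DeWitt--Quas \cite{BDQ}. Doubling scales while controlling cancellation is familiar from quasi-periodic cocycles \cite{GS}, as is varying a potential on finer and finer scales \cite{Chan}. In that setting the base dynamics is fixed, whereas here it changes with the perturbation.

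\subsection{Conventions and Use of Constants}
Let $\sG$ be $\SL_d(\R)$ or $\Sp_d(\R)$, according to the form on $M$. Let $\fg$ be its Lie algebra and $\sK=\sG\cap O(d)$. We fix a Riemannian distance on $M$.

We partition $M$ into finitely many \textit{pieces}, each relatively compact in a chart in which the form is standard. We can do this so that the union $\Sigma$ of their boundaries satisfies
\[
m\{\dist(\cdot,\Sigma)\leq\rho\}\leq C\rho\qquad\text{for all }\rho>0.
\]
At each point we use the chart of its piece. The derivatives of conservative maps are then matrices in $\sG$ which obey the chain rule. On balls which miss $\Sigma$ we use the linear structure of the chart.

The constants $C,c>0$ may change from line to line. They may depend on $M$, $\epsilon$, the H\"older exponents and $f_0$, unless we say otherwise. They do not depend on the time $T$, or on which layer is being considered. We always take $\epsilon$ small in terms of $M$, and we allow perturbations of size $C\epsilon$.

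\section{Gaps from Random Layers}\label{sec:layers}

\subsection{Construction of the Layers}
In this subsection constants depend only on $M$. For $\kappa\in(0,1/4)$, the \textit{$\kappa$-core} of a cube of side $\ell$ is the set of its points at distance at least $\kappa\ell$ from the boundary.

\begin{lemma}\label{lem:bump}
For $\theta=(v,Y)\in\R^d\times\fg$ with $|\theta|\leq c\kappa^3$, there is a smooth conservative diffeomorphism $b_\theta$ of $\R^d$, depending smoothly on $\theta$, with the following properties. It is supported in the interior of $[-\frac12,\frac12]^d$, it equals $y\mapsto e^Yy+v$ on the $\kappa$-core, and $\|b_\theta-\id\|_{C^2}\leq C\kappa^{-3}|\theta|$.
\end{lemma}

\begin{proof}
The map $y\mapsto e^Yy+v$ is the time-one map of an affine vector field of size $O(|\theta|)$. Contracting this field with the standard form gives a closed form, which has a polynomial primitive. Multiply the primitive by a cutoff which equals one on the $\kappa/2$-core and is supported in the $\kappa/4$-core. The corresponding conservative vector field has $C^2$ norm at most $C\kappa^{-3}|\theta|$, and we take its time-one map.
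\end{proof}

Let $Q$ be a cube of side $\ell$ and center $q$ in the interior of a piece. Rescaling gives a \textit{bump} $b_Q$ supported in $Q$, with parameter $\theta_Q=(v,Y)$, such that
\begin{equation}\label{eq:core}
b_Q(y)=q+e^Y(y-q)+\ell v\qquad\text{on the core of }Q.
\end{equation}

We define an \textit{affine layer} $\sA$ of scale $\ell$ and small amplitude $\sigma$ as follows. Take $\kappa=1/(4d+4)$. Fix a smooth function $\varphi$, supported in the unit ball of $\R^d\times\fg$, with $\int\varphi^2=1$. For $0\leq j\leq d$ consider the grid of side $\ell$ shifted by $\frac{j\ell}{d+1}(1,\dots,1)$ in each chart. Put a bump on each of its cubes which lies in the interior of the corresponding piece. The parameters are independent, with density
\[
p(\theta)=\sigma^{-d-\dim\fg}\varphi(\theta/\sigma)^2 .
\]
Then $\sA$ is the composition of these bumps, one grid after another. For $\beta\in[0,1]$ it satisfies
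\begin{equation}\label{eq:layer}
\dist(\sA(y),y)\leq C\sigma\ell,\qquad\|\sA-\id\|_{C^{1+\beta}}\leq C\sigma\ell^{-\beta}.
\end{equation}

We will compose layers whose amplitudes have a small sum. All partial compositions are then uniformly bi-Lipschitz, and by the chain rule their $C^{1+\beta}$ distance to the identity is at most $C\sum\sigma\ell^{-\beta}$. If this sum is finite, then an infinite composition $\cdots\circ\sA_2\circ\sA_1$ converges in $C^{1+\beta}$, uniformly in the parameters. Its law therefore has compact support.

We record two properties of an affine layer.
\begin{enumerate}
\item[(L1)] If $\dist(y,\Sigma)\geq C\ell$, then there is a cube $Q$ such that, for all values of the parameters, the image of $y$ lies in the core of $Q$ at the moment when $b_Q$ is applied.
\item[(L2)] If $y$ is in the core of $Q$ and $z=b_Q(y)$, then $(z,Y)$ has a density bounded by $C(\sigma\ell)^{-d}\sigma^{-\dim\fg}$ and supported in $\{|z-y|\leq C\sigma\ell,\ |Y|\leq\sigma\}$.
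\end{enumerate}
For (L1), each coordinate of $y$ is at distance less than $2\kappa\ell$ from the hyperplanes of at most one grid. So $y$ lies in a $2\kappa$-core for one of the $d+1$ grids, and the earlier grids move it by less than $\kappa\ell$. Property (L2) follows from \eqref{eq:core}.

\subsection{A Finite Time Gap}\label{sec:finite-gap}
Suppose that $f=f^+\circ\sA\circ f^-$, where $f^\pm$ are conservative $C^1$ diffeomorphisms independent of the affine layer $\sA$, and $f^-$ is uniformly bi-Lipschitz. Let $x_0$ have law $m$, independently of $f$, and put $x_j=f^j(x_0)$. Given $f$, each $x_j$ has law $m$.

For a cube $Q$ of the layer, write
\[
f=\phi^+\circ b_Q\circ\phi^-,\qquad f_Q=\phi^+\circ\phi^-,
\]
where $\phi^\pm$ do not depend on $\theta_Q$. The orbit \textit{visits} $Q$ at time $j$ if $\phi^-(x_j)\in Q$. There is a constant $C_0$ such that two visits to one cube, at times $j$ and $j'$, force $\dist(x_j,x_{j'})\leq C_0\ell$. Define the event
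\[
\Sep(T,\ell)=\{\dist(x_j,x_{j'})>C_0\ell\ \text{ for all }0\leq j<j'\leq T\}.
\]
Call a time $j$ \textit{regular} if (L1) applies to $f^-(x_j)$. A given time fails to be regular with probability at most $C\ell$.

\begin{proposition}\label{prp:gap}
For $1\leq k<d$ and $T\geq1$,
\[
\PP\Bigl(\Sep(T,\ell),\ \log\frac{s_k}{s_{k+1}}\bigl(Df^T(x_0)\bigr)\leq c\sigma^2T\Bigr)\leq CT\ell+Ce^{-c\sigma^2T}.
\]
\end{proposition}

We need some notation. Order the standard basis so that each $B\in\sG$ can be written as $K_1\operatorname{diag}(s_1,\dots,s_d)K_2$ with $K_1,K_2\in\sK$. Let $\mathcal E_j$ be the $\sK$-orbit of $e_1\wedge\dots\wedge e_j$. This decomposition gives $w_B,w'_B\in\mathcal E_j$ such that
\begin{equation}\label{eq:cartan}
(\wedge^jB)w_B=\|\wedge^jB\|w'_B,\qquad\|(\wedge^jB)w\|\geq\|\wedge^jB\|\,|\langle w,w_B\rangle|\quad\text{for all }w.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prp:gap}]
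In the symplectic case we may assume $k\leq d/2$, by the symmetry of the singular values. Let $\mathcal F$ be the $\sK$-orbit of the coordinate flag of dimensions $k-1,k,k+1$, with its invariant probability measure. The group $\sG$ acts on $\mathcal F$. We write its points as $F=(U,W,V)$. Given $(U,V)$, the subspace $W$ is uniformly distributed on the projective line $\mathbb P(V/U)$. Put
\[
J(B,F)=\frac{(\det_WB)^2}{\det_UB\,\det_VB},
\]
where $\det_WB$ is the factor by which $B$ multiplies volume on $W$. This is a multiplicative cocycle, and $J^{-1}$ is the Jacobian at $W$ of the induced map $\mathbb P(V/U)\to\mathbb P(BV/BU)$.

For a bounded Borel function $\psi$ on $M\times\mathcal F$ and a conservative diffeomorphism $\phi$, define
\begin{gather*}
\|\psi\|_*=\sup_{x,U,V}\|\psi(x,U,\cdot,V)\|_{L^2(\mathbb P(V/U))},\\
\pi_\phi\psi(x,F)=J(D\phi(x),F)^{-1/2}\,\psi(\phi(x),D\phi(x)F).
\end{gather*}
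By the change of variables formula, $\pi_\phi$ is an isometry on each fiber. Also $\pi_{\phi'\circ\phi}=\pi_\phi\pi_{\phi'}$. The following claim is our version of the argument in \cite{Drogin}.

\begin{claim}\label{clm:contract}
If $y$ is in the core of $Q$, then for every $(U,V)$,
\[
\bigl\|\E_{\theta_Q}\pi_{b_Q}\psi(y,U,\cdot,V)\bigr\|_{L^2}^2\leq(1+c\sigma^2)^{-1}\|\psi\|_*^2 .
\]
\end{claim}

\begin{proof}[Proof of the claim]
Fix $F=(U,W,V)$. Let $e$ be a unit vector in $W$ orthogonal to $U$. In the volume-preserving case let $e'$ be a unit vector in $V$ orthogonal to $W$. In the symplectic case let $e'$ be the image of $e$ under the standard complex structure. Then $N=ee^T-e'e'^T$ belongs to $\fg$, the flow $e^{tN}$ fixes $F$, and $J(e^{tN},F)=e^{\nu t}$ with $\nu\in\{1,2\}$.

We lift this flow to the parameters. Define $\theta^t=(v^t,Y^t)$ by requiring that $e^{Y^t}=e^Ye^{tN}$ and that the point $z=q+e^Y(y-q)+\ell v$ stays fixed. Since $|y-q|\leq C\ell$, this is the flow of a vector field $\mathcal X$ whose $C^1$ norm near $\theta=0$ is at most $C$. The function
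\[
\chi(\theta)=\pi_{b_Q}\psi(y,F)=J(e^Y,F)^{-1/2}\psi(z,e^YF)
\]
satisfies $\chi(\theta^t)=e^{-\nu t/2}\chi(\theta)$. Integrate this identity against $p$, change variables so that the flow acts on $p$, and differentiate at $t=0$. We get
\[
\frac\nu2\,\E\chi=\E[\chi S],\qquad S=\frac{\operatorname{div}(p\mathcal X)}{p}.
\]
Here $\E S=0$, and the form of $p$ gives $\E S^2\leq C\sigma^{-2}$. By Cauchy--Schwarz, $(\E\chi)^2\leq C\sigma^{-2}\Var\chi$. Equivalently,
\[
(\E\chi)^2\leq(1+c\sigma^2)^{-1}\E\chi^2 .
\]
Now integrate over $W$ and use that $\pi_{b_Q}$ is an isometry on each fiber.
\end{proof}

Condition on $f^\pm$. Consider the \textit{resampled} system, in which the $j$-th step uses an independent copy of $\sA$. Let $P$ be the derivative of its first $T$ steps at $x_0$, and let $\mathcal R$ be the event that the times $0,\dots,T-1$ are regular. Then
\[
\E\bigl[J(P,F)^{-1/2};\mathcal R\mid x_0\bigr]=\mathcal T^T1(x_0,F),\qquad
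\mathcal T\psi=\pi_{f^-}\bigl(1_{\rm reg}\,\E\pi_{\sA}\pi_{f^+}\psi\bigr),
\]
where $1_{\rm reg}$ is the indicator of the points covered by (L1). At such a point, take the cube $Q$ given by (L1) and condition on all other parameters. Claim \ref{clm:contract} and Minkowski's inequality give $\|\mathcal T\psi\|_*\leq e^{-c\sigma^2}\|\psi\|_*$. Hence
\[
\E\Bigl[\int_{\mathcal F}J(P,F)^{-1/2}\,dF;\mathcal R\Bigr]\leq e^{-c\sigma^2T}.
\]

A nonzero real-analytic function on the connected compact group $\sK$ has an integrable logarithm. So by \eqref{eq:cartan}, the average of $\log\|(\wedge^jP)w\|$ over $w\in\mathcal E_j$ equals $\log\|\wedge^jP\|+O(1)$. It follows that $\int\log J(P,F)\,dF=\log(s_k/s_{k+1})(P)+O(1)$. Jensen's inequality now gives
\[
\E\bigl[(s_{k+1}/s_k)^{1/2}(P);\mathcal R\bigr]\leq Ce^{-c\sigma^2T}.
\]

Finally, couple the two systems by revealing the parameter of a cube when it is first visited. Their orbits and derivatives agree until some cube is visited twice, which does not occur on $\Sep(T,\ell)$. Markov's inequality and the bound on irregular times finish the proof.
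\end{proof}

\section{Proof of Theorem \ref{thm:sums}}\label{sec:sums}

Throughout this section, $\sA_n$ are independent affine layers of scale $2^{-n}$ and amplitude $\sigma_n$. We assume that $\sum\sigma_n$ is small and that $\sigma_n\geq c2^{-bn}$ for some $b\in(0,1)$. Put
\begin{equation}\label{eq:model}
h_0=\cdots\circ\sA_2\circ\sA_1,\qquad f=f_1\circ h_0\circ f_0,\qquad\gamma=\log_2(1+b)<1,
\end{equation}
where $f_0,f_1$ are fixed conservative $C^1$ diffeomorphisms. Each $\sA_n$ fits the setting of Section \ref{sec:finite-gap}. Constants may depend on the sequence $(\sigma_n)$, but \textit{they do not depend on $f_1$}.

\subsection{Estimates on Close Returns}
An orbit which passes through an isolated point is unlikely to close up.

\begin{lemma}\label{lem:closing}
Let $0\leq u<t$, $n\geq1$ and $\rho>0$. The probability that $\dist(x_t,x_0)\leq\rho$, and that
\[
\dist(x_j,x_u)>C_02^{-n}\quad\text{for all }0\leq j<t\text{ with }j\neq u,
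\]
is at most $C2^{-n}+C(2^n\rho/\sigma_n)^d$.
\end{lemma}

\begin{proof}
The first term accounts for $u$ not being regular for $\sA_n$. Otherwise the orbit visits the core of some cube $Q$ of this layer at time $u$, and does not visit $Q$ at any other time before $t$. Then $y=\phi^-f_Q^u(x_0)$ lies in the core of $Q$, and
\[
x_t=f_Q^{t-u-1}\phi^+\bigl(b_Q(y)\bigr).
\]
Condition on everything except $\theta_Q$. This fixes $x_0$, $y$ and the volume-preserving map $f_Q^{t-u-1}\phi^+$. So $b_Q(y)$ must lie in a fixed set of volume at most $C\rho^d$. By (L2), this has probability at most $C(2^n\rho/\sigma_n)^d$.

The point $\phi^-f_Q^u(x_0)$ has law $m$, so it lies in $Q$ with probability $m(Q)$. Since $\sum_Qm(Q)\leq d+1$, summing over $Q$ proves the lemma.
\end{proof}

\begin{proposition}\label{prp:separation}
For all integers $T,u\geq1$ there is an integer $n=n(T,u)$ with $u\leq n\leq CuT^\gamma$ such that
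\[
\PP\bigl(\Sep(T,2^{-n})^c\bigr)\leq CT^32^{-u}.
\]
If $\sigma_n=\epsilon n^{-2}$, $T\geq2$ and $u=\lceil4\log_2T\rceil$, then $n\leq C\log^2T$.
\end{proposition}

\begin{proof}
Define
\[
n_0=u,\qquad n_{j+1}=n_j+u+\lceil\log_2(1/\sigma_{n_j})\rceil .
\]
Let $E_j$ be the event that $\dist(x_t,x_{t'})\leq C_02^{-n_{j+1}}$ for some $0\leq t<t'\leq T$ with $t'-t\leq2^j$. Put $E_{-1}=\emptyset$.

Suppose $E_j\setminus E_{j-1}$ occurs, and take such a pair $t,t'$. For $j\geq1$, the time $t+\lfloor(t'-t)/2\rfloor$ is within $2^{j-1}$ of every time in $[t,t')$. Since $E_{j-1}$ fails, the corresponding point is at distance more than $C_02^{-n_j}$ from the points at all other times in $[t,t')$. For $j=0$ there are no other such times. Apply Lemma \ref{lem:closing} to the orbit of $x_t$, with the layer $\sA_{n_j}$, and sum over pairs. We get
\[
\PP(E_j\setminus E_{j-1})\leq CT^2\Bigl(2^{-n_j}+\bigl(2^{n_j-n_{j+1}}/\sigma_{n_j}\bigr)^d\Bigr)\leq CT^22^{-u}.
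\]
Sum over $0\leq j\leq j_*=\lceil\log_2T\rceil$, and take $n=n_{j_*+1}$. Since $n_{j+1}\leq(1+b)n_j+u+C$, we have $n\leq Cu(1+b)^{j_*}\leq CuT^\gamma$.

In the special case, the bound just proved gives $n_j\leq CT$ for $j\leq j_*$. Hence each increment $n_{j+1}-n_j$ is at most $C\log T$.
\end{proof}

\subsection{From Finite to Infinite Time}
Write $a^k_T(x)=\log\|\wedge^kDf^T(x)\|$.

\begin{proposition}\label{prp:rate}
For all $k\leq d$ and $T\geq1$,
\[
0\leq\E\bigl[a^k_T(x_0)-T\Lambda_k(f,x_0)\bigr]\leq CT^\gamma\log(2T).
\]
\end{proposition}

\begin{proof}
Let $\mathcal D_T=a_T^k(x_0)+a_T^k(x_T)-a^k_{2T}(x_0)\geq0$. By the subadditive ergodic theorem, the expectation in the statement equals
\[
\sum_{j\geq0}2^{-j-1}\E\mathcal D_{2^jT}.
\]
So it is enough to show that $\E\mathcal D_T\leq CT^\gamma\log(2T)$. This follows from the tail bound
\begin{equation}\label{eq:defect}
\PP(\mathcal D_T>CuT^\gamma)\leq CT^32^{-u}\qquad(u=1,2,\dots),
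\end{equation}
which we now prove.

\begin{claim}\label{clm:sublevel}
For $w,w'\in\mathcal E_k$ and $\rho>0$, the set of $Y\in\fg$ with $|Y|\leq1$ and $|\langle(\wedge^ke^Y)w,w'\rangle|\leq\rho$ has measure at most $C\rho^c$.
\end{claim}

\begin{proof}[Proof of the claim]
The function $Y\mapsto\langle(\wedge^ke^Y)w,w'\rangle$ is entire. It is not identically zero, because $\sK$ acts transitively on $\mathcal E_k$ and lies in $\exp\fg$. So near each triple $(Y,w,w')$, a directional derivative in $Y$ of some order is bounded away from zero. Apply the one-dimensional sublevel set estimate along lines in that direction, and use compactness.
\end{proof}

Let $n=n(2T,u)$. Outside an event of probability $CT^32^{-u}$, the event $\Sep(2T,2^{-n})$ holds and the time $T$ is regular for $\sA_n$. Then the orbit visits the core of some cube $Q$ at time $T$, and does not visit $Q$ at any other time before $2T$. With $y=\phi^-f_Q^T(x_0)$ and $z=b_Q(y)$, we have
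\[
Df^{2T}(x_0)=B'e^YB,\qquad B=D(\phi^-f_Q^T)(x_0),\qquad B'=D(f_Q^{T-1}\phi^+)(z).
\]
Since $\phi^-$ is uniformly bi-Lipschitz,
\[
a_T^k(x_0)\leq\log\|\wedge^kB\|+C,\qquad a^k_T(x_T)\leq\log\|\wedge^kB'\|+C.
\]
So \eqref{eq:cartan} gives
\[
\mathcal D_T\leq C-\log\bigl|\langle(\wedge^ke^Y)w'_B,w_{B'}\rangle\bigr|.
\]

Condition on everything except $\theta_Q$. Then $B$ is fixed, and $B'$ depends on $\theta_Q$ only through $z$. By (L2) and Claim \ref{clm:sublevel}, the inner product is smaller than $\rho$ in absolute value with probability at most $C\sigma_n^{-\dim\fg}\rho^c$. For $\rho=2^{-C'n}$ with $C'$ large, this is at most $C2^{-n}$. Summing over $Q$ as in Lemma \ref{lem:closing}, and using $u\leq n\leq CuT^\gamma$, proves \eqref{eq:defect}.
\end{proof}

\subsection{Completion of the Proof of Theorem \ref{thm:sums}}
Choose $b\in(\beta,1)$, and let $h=h_0$ with $\sigma_n=\epsilon2^{-bn}$. By \eqref{eq:layer} this is a perturbation of class $C^{1+\beta}$. Let $f_*$ be any conservative $C^1$ diffeomorphism. Proposition \ref{prp:rate}, with $T=1$, $f_0=\id$ and $f_1=f_*$, gives
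\[
\E\int\Lambda_k(f_*\circ h,x)\,dm=\E\int\log\|\wedge^kD(f_*\circ h)\|\,dm+O(1),
\]
uniformly in $f_*$. Since $h$ is conservative and $C^1$-close to the identity, the right side equals $\int\log\|\wedge^kDf_*\|\,dm+O(1)$. Finally, $f_*\circ h$ and $h\circ f_*$ are conjugate by $f_*$, so their integrated exponents agree. \qed

\section{Separation for Polynomial Times}\label{sec:poly}

We now construct the perturbation of Theorem \ref{thm:gaps} for $\alpha>0$. Replacing $\alpha$ by $\alpha/3$, we may assume $\alpha\leq1/3$. Let $\eta$ be a small multiple of $\alpha$, the multiple depending only on $d$, and put
\[
a=\frac{\eta}{8d},\qquad\beta=\frac a{40}.
\]
Take $r_1$ small and $r_{i+1}=\exp(-1/r_i)$. We use three independent families of layers.
\begin{itemize}
\item The affine layers $\sA_n$ of Section \ref{sec:sums}, with $\sigma_n=\epsilon2^{-n/2}$.
\item \textit{Translation layers} $\sB_i$. These use a single grid of side $r_i$ and cores with $\kappa=r_i^a$. The parameters are $\theta_Q=(v,0)$, with $v$ independent and uniform in the ball of radius $\epsilon r_i^{4a}$. By Lemma \ref{lem:bump}, $\sB_i$ satisfies \eqref{eq:layer} with $\ell=r_i$ and $\sigma=\epsilon r_i^a$.
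\item Affine layers $\sS_i$ of scale $r_i^2$ and amplitude $\epsilon r_i^{a/16}$.
\end{itemize}
Define
\begin{equation}\label{eq:h}
h=(\cdots\circ\sS_2\circ\sB_2\circ\sS_1\circ\sB_1)\circ h_0,\qquad f=h\circ f_0,
\end{equation}
where $f_0$ is conservative and $C^{1+\alpha}$. For each family $\sum\sigma\ell^{-\beta}\leq C\epsilon$, so $h$ is a perturbation of class $C^{1+\beta}$.

\begin{proposition}\label{prp:poly}
Let $T_i=\lfloor r_i^{-a/2}\rfloor$. Then $\PP(\Sep(T_i,r_i))\to1$ as $i\to\infty$.
\end{proposition}

Fix a large $i$, and write
\[
r=r_i,\qquad T=T_i,\qquad L=r^{-\eta},\qquad\delta=\epsilon r^{1+4a}.
\]
Factor $f=R\circ\sB_i\circ g$. The map $R$ consists of $\sS_i$ and the later layers, so it moves points by at most $Cr^2$. By \eqref{eq:layer},
\[
\|g^{\pm1}\|_{C^1}\leq C,\qquad\|g^{\pm1}\|_{C^{1+\alpha}}\leq Cr_{i-1}^{-2}=C\log^2(1/r).
\]
For large $i$, the time $T$, these norms and all constants are smaller than $L$. In expressions $L^C$ the exponent $C$ will depend only on $d$. We choose $\eta$ so that $L^Cr^{\alpha/20}\to0$ for each of the finitely many exponents which occur.

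Call a point $x$ \textit{$t$-tame} if
\[
\dist(g^jx,\Sigma)\geq r^{1/20}\quad\text{and}\quad\|Dg^{j'-j}(g^jx)\|\leq L\qquad\text{for all }0\leq j\leq j'\leq t.
\]
The following estimate is proved in the appendix.

\begin{lemma}\label{lem:tame}
Let $x$ have law $m$, independently of $g$. For large $i$, the probability that there is $t\in[1,T]$ such that $x$ is $t$-tame and $|g^tx-x|\leq r^{1/2}$ is at most $r^{1/20}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prp:poly}]
The layer $\sB_i$ translates the core of each of its cubes by an independent vector, uniform in the ball of radius $\delta$. Let $\xi_0,\xi_1,\dots$ be independent vectors with this law. Given $g$ and $R$, consider the Markov chain
\[
X_0=x_0,\qquad X_{j+1}=R\bigl(g(X_j)+\xi_j\bigr),
\]
killed when $g(X_j)$ is not in a core. As in Proposition \ref{prp:gap}, we couple it with the orbit of $f$ so that they agree until the chain is killed or visits a cube twice. Thus it suffices to show that, with probability tending to one, the chain survives to time $T$ and its points are more than $C_0r$ apart.

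For fixed $\xi_j$, one step of the chain is injective and preserves volume. Hence \textit{any upper bound on the density of $X_j$ persists at later times}. In particular the law of $X_j$, on survival, is at most $m$. The cores cover all but $Cr^a$ of the volume, so the chain is killed before time $T$ with probability at most $CTr^a\to0$.

By the same domination and the Markov property, it remains to prove that for $1\leq t\leq T$,
\begin{equation}\label{eq:return}
\PP\bigl(\text{the chain survives to time }t,\ \dist(X_t,X_0)\leq C_0r\bigr)\leq Cr^{\eta/2}.
\end{equation}
Indeed, there are at most $T^2\leq r^{-\eta/16}$ pairs of times.

Condition on $g$, $R$ and $X_0=x$. Discarding an event of probability $CTr^{1/20}$, we assume that $\dist(g^jx,\Sigma)\geq r^{1/20}$ for $j\leq T$. Let $t'$ be the first time for which $x$ is not $t'$-tame, or $t'=t$ if $x$ is $t$-tame. All derivatives of iterates of $g$ along the orbit of $x$ in the time interval $[0,t']$ have norm at most $CL$.

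\begin{claim}\label{clm:linear}
For $j\leq t'$, on survival,
\[
X_j-g^jx=\sum_{l<j}Dg^{j-l-1}(g^{l+1}x)\,\xi_l+O(L^Cr^{1+\alpha}).
\]
In particular $|X_j-g^jx|\leq L^3r$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\Delta_j=X_j-g^jx$. While $|\Delta_j|\leq L^3r$, we have
\[
\Delta_{j+1}=Dg(g^jx)\Delta_j+\xi_j+O\bigl(L|\Delta_j|^{1+\alpha}+r^2\bigr).
\]
Variation of constants gives the formula at time $j+1$. Its right side is at most $CTL\delta+L^Cr^{1+\alpha}\leq L^3r$, which closes the induction.
\end{proof}

Suppose first that $x$ is $t$-tame. By the claim, $\dist(X_t,x)\leq C_0r$ implies $|g^tx-x|\leq r^{1/2}$. By Lemma \ref{lem:tame}, this case contributes at most $r^{1/20}$.

Suppose next that $x$ is not $t$-tame. Then $\|Dg^{t'-l}(g^lx)\|>L$ for some $l\leq t'-2$. So $B=Dg^{t'-l-1}(g^{l+1}x)$ has norm at least $cL$. The error in Claim \ref{clm:linear} is smaller than $\delta$, and therefore
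\[
g(X_{t'-1})=B\xi_l+\zeta+O(\delta),
\]
where $\zeta$ is independent of $\xi_l$. It follows that $g(X_{t'-1})$ lies in any given ball of radius $\delta$ with probability at most $C/L$. After we add the independent vector $\xi_{t'-1}$, the density is at most $C\delta^{-d}/L$. This bound persists until time $t$. So in this case the conditional probability of the event in \eqref{eq:return} is at most
\[
C(r/\delta)^d/L\leq Cr^{\eta-4ad}=Cr^{\eta/2}.
\]
Adding the three contributions gives \eqref{eq:return}.
\end{proof}

\section{Proof of Theorem \ref{thm:gaps} and Corollary \ref{cor:density}}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
If $\alpha>0$, take $h$ from \eqref{eq:h}. If $\alpha=0$, take $h=h_0$ with $\sigma_n=\epsilon n^{-2}$. Let $f=h\circ f_0$. In both cases, after conditioning on any layers $\sB_i$ and $\sS_i$, the map $f$ has the form \eqref{eq:model} with $b=1/2$. Since $\log_2(3/2)<2/3$, Proposition \ref{prp:rate} gives
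\begin{equation}\label{eq:rate}
\E\bigl[a_T^k(x_0)-T\Lambda_k(f,x_0)\bigr]\leq CT^{2/3}.
\end{equation}

In both cases there is also a sequence $T\to\infty$, and for each such $T$ an affine layer of $h$ with scale $\ell$ and amplitude $\sigma$, such that
\[
\PP(\Sep(T,\ell))\to1,\qquad T\ell\to0,\qquad\sigma^2T\geq cT^{3/4}.
\]
For $\alpha>0$, take $T=T_i$ and the layer $\sS_i$, and use Proposition \ref{prp:poly}. For $\alpha=0$, take the layer $\sA_n$ with $n=n(T,\lceil4\log_2T\rceil)$, and use Proposition \ref{prp:separation}. In that case $\sigma\geq c\log^{-4}T$.

Fix $1\leq k<d$, and put
\[
\Gamma_T=\log\frac{s_k}{s_{k+1}}\bigl(Df^T(x_0)\bigr)=2a_T^k(x_0)-a_T^{k-1}(x_0)-a_T^{k+1}(x_0)\geq0.
\]
By Proposition \ref{prp:gap}, along our sequence,
\begin{equation}\label{eq:finite}
\PP(\Gamma_T\geq cT^{3/4})\to1 .
\end{equation}

Let $Z$ be the event that $\lambda_k(f,x_0)=\lambda_{k+1}(f,x_0)$. It is invariant under the measure-preserving map $(h,x)\mapsto(h,f(x))$. By subadditivity, $a_T^j-T\Lambda_j$ has nonnegative integral over every invariant event, for every $j$. Applying this to $Z^c$ with $j=k$ shows that \eqref{eq:rate} remains true when the expectation is restricted to $Z$. Applying it to $Z$ with $j=k\pm1$ then gives
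\[
\E[\Gamma_T;Z]\leq T\,\E[2\Lambda_k-\Lambda_{k-1}-\Lambda_{k+1};Z]+CT^{2/3}=CT^{2/3}.
\]
On the other hand, \eqref{eq:finite} gives $\E[\Gamma_T;Z]\geq cT^{3/4}(\PP(Z)-o(1))$. Hence $\PP(Z)=0$, and the theorem follows from Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
Let $\epsilon\to0$ in Theorem \ref{thm:gaps}, and choose for each $\epsilon$ a realization of $h$ for which the conclusion holds. Then $h\circ f_0\to f_0$ in $C^{1+\beta}$. The exponents of $h\circ f_0$ are distinct and sum to zero, so $\lambda_1>0$ almost everywhere. Pesin's formula \cite{Pesin77} states that the entropy of a conservative $C^{1+\beta}$ diffeomorphism on an invariant set is the integral of the sum of its positive exponents. This gives (1).

If $d=2$, or in the symplectic case, then $\lambda_{d/2}=-\lambda_{d/2+1}$. Simplicity therefore forces every exponent to be nonzero. The rest of (2) is Pesin's ergodic decomposition theorem for conservative $C^{1+\beta}$ diffeomorphisms with nonzero exponents \cite{Pesin77}.
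\end{proof}

\appendix

\section{Returns of Tame Orbits}

We prove Lemma \ref{lem:tame}, keeping the notation of Section \ref{sec:poly}. In this appendix $x_j=g^jx$ and $t\leq T$. We begin with a distortion estimate.

\begin{claim}\label{clm:distortion}
Let $x$ be $t$-tame, let $0\leq j,j'\leq t$, and suppose $|y-x_j|\leq r^{1/10}$. Then
\[
|g^{j'-j}y-x_{j'}|\leq L^C|y-x_j|,\qquad\|Dg^{j'-j}(y)-Dg^{j'-j}(x_j)\|\leq L^C|y-x_j|^\alpha .
\]
\end{claim}

\begin{proof}
The derivatives along the orbit have determinant one, so their inverses have norm at most $L^{d-1}$. It is therefore enough to treat $j'\geq j$ with $L^d$ in place of $L$, since the other case is the same statement for $g^{-1}$.

The differences $\Delta_l=g^{l-j}y-x_l$ satisfy $\Delta_{l+1}=Dg(x_l)\Delta_l+O(L|\Delta_l|^{1+\alpha})$. Since $L^Cr^{\alpha/10}$ is small, variation of constants and induction give $|\Delta_l|\leq2L^d|\Delta_j|$. This is much less than the distance from $x_l$ to $\Sigma$. So each factor of the derivative changes by at most $E=L^C|\Delta_j|^\alpha$. Expanding the product bounds the total change by $L^d((1+L^dE)^T-1)\leq L^CE$.
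\end{proof}

Next we show that at most close returns the derivative is near the identity. Let $\mathcal N_t$ be the set of $t$-tame points with
\[
|x_t-x|\leq r^{1/5},\qquad\|Dg^t(x)-1\|>1/L.
\]

\begin{claim}\label{clm:measure}
For every realization of $g$, $m(\mathcal N_t)\leq CLr^{1/10}$.
\end{claim}

\begin{proof}
Cover $\mathcal N_t$ by balls of radius $r^{1/10}$ with bounded overlap, centered at points of $\mathcal N_t$. For a center $x$, choose unit vectors $e,e'$ with $\langle(Dg^t(x)-1)e,e'\rangle>1/L$. By Claim \ref{clm:distortion}, throughout the ball the function $y\mapsto\langle g^ty-y,e'\rangle$ has derivative at least $1/(2L)$ in the direction $e$. Hence $\mathcal N_t$ meets each line in this direction, within the ball, in length at most $CLr^{1/5}$. So it fills a fraction at most $CLr^{1/10}$ of the ball.
\end{proof}

The last claim says that a first return contains no shorter return, even at a much larger scale.

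\begin{claim}\label{clm:simple}
Suppose $x\notin\bigcup_{t\leq T}\mathcal N_t$. Let $t\in[1,T]$ be the least time such that $x$ is $t$-tame and $|x_t-x|\leq r^{1/2}$. Then the points $x_0,\dots,x_{t-1}$ are more than $r^{1/4}$ apart.
\end{claim}

\begin{proof}
Otherwise two of them, with indices differing by some $t_1\in[1,t-1]$, are within $r^{1/4}$. By Claim \ref{clm:distortion}, both $x_{j+t_1}$ and $x_{j+t}$ are then within $L^Cr^{1/4}$ of $x_j$, for all $0\leq j\leq t$. Thus
\[
\dist\bigl(x_j,x_{(j+t_1)\bmod t}\bigr)\leq L^Cr^{1/4}\qquad(0\leq j<t).
\]
Let $t_0=\gcd(t,t_1)<t$. Starting from $0$ and adding $t_1$ modulo $t$, we reach $t_0$ in at most $t$ steps. So $|x_{t_0}-x|\leq L^Cr^{1/4}\leq r^{1/5}$.

The point $x$ is $t_0$-tame and is not in $\mathcal N_{t_0}$, so $\|Dg^{t_0}(x)-1\|\leq1/L$. By Claim \ref{clm:distortion}, $\|Dg^{t_0}-1\|\leq2/L$ on the ball of radius $r^{1/10}$ about $x$. While the points $x_{jt_0}$ stay in this ball, the increments $v_j=x_{(j+1)t_0}-x_{jt_0}$ satisfy
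\[
|v_{j+1}-v_j|\leq\frac2L|v_j|.
\]
Since $T/L$ is small and $2Tr^{1/5}\leq r^{1/10}$, induction shows that for $j\leq T$ the points do stay in the ball and $|v_j-v_0|\leq|v_0|/2$. Summing the first $t/t_0\geq2$ increments gives
\[
|x_t-x|\geq\frac t{2t_0}|v_0|\geq|x_{t_0}-x|.
\]
Hence $|x_{t_0}-x|\leq r^{1/2}$, which contradicts the minimality of $t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tame}]
By Claim \ref{clm:measure}, the union of the sets $\mathcal N_t$ has measure at most $CTLr^{1/10}$. Outside this union, Claim \ref{clm:simple} shows that on the event in the lemma there is $t\leq T$ with $|x_t-x_0|\leq r^{1/2}$ and $\dist(x_j,x_0)>r^{1/4}$ for $0<j<t$.

After conditioning on the layers $\sB_j$ and $\sS_j$ with $j<i$, the map $g$ has the form \eqref{eq:model}. Apply Lemma \ref{lem:closing} to $g$, with $u=0$, $\rho=Cr^{1/2}$, and the least $n$ such that $C_02^{-n}\leq r^{1/4}$. Since $\sigma_n=\epsilon2^{-n/2}$, each $t$ contributes at most
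\[
Cr^{1/4}+C\bigl(r^{1/2}/r^{3/8}\bigr)^d\leq Cr^{1/4}.
\]
The total probability is at most $CT(Lr^{1/10}+r^{1/4})$, which is less than $r^{1/20}$ for large $i$.
\end{proof}

\end{document}
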